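\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\sV}{\mathcal V}
\newcommand{\Fb}{\overline F}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title{Generation by Elliptic Polylogarithms\\ over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over a global function field $F$. We show that for every $n\geq1$ the group $H^1(F,\Sym^nV_\ell E(1))$ is spanned by values of the elliptic polylogarithm. We then compute the cohomology of Goncharov's elliptic complexes, with relations imposed in Zagier's manner, in all weights and degrees. It is concentrated in degree one, where it is a $\Q$-structure on that group. This proves the $\ell$-adic form, in characteristic $p$, of the generation conjecture for mixed elliptic motives.
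\end{abstract}

\section{Introduction}

The mixed motives built from an elliptic curve $E$ are expected to have an explicit description, like that of mixed Tate motives by polylogarithms. Patashnick \cite{P} constructed a candidate for their category from algebraic cycles. He conjectured that certain cycles, the counterparts of the elliptic polylogarithm of Beilinson and Levin \cite{BeL}, generate the groups
$$\mathrm{Ext}^1(\Sym^nh^1(E)(-1),\Q)=\mathrm{Ext}^1(\Q,\Sym^nh_1(E)(1))$$
which govern $L(\Sym^nE,n+1)$. The same expectation is the surjectivity half of the elliptic Zagier conjecture (\cite{G}, \cite{W}, \cite{W2}). The polylogarithm produces an extension from any divisor on $E$ which satisfies a long list of conditions. The difficulty is to show that there are enough such divisors.

Throughout, $F$ is a global function field of characteristic $p$, with separable closure $\Fb$ and Galois group $G_F$, and $E/F$ is a non-isotrivial elliptic curve. In particular $E$ has no complex multiplication. We fix a prime $\ell\neq p$ and put $J=E(\Fb)\otimes\Q$ and $V=V_\ell E$. The expected picture has three parts.

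\begin{description}
\item[Special elements:] Each point $P\neq0$ has symbols $\{P\}_j$. They span $\Q$-vector spaces $\sB_j$, with $\sB_1=J$ and a differential $\delta\{P\}_j=\{P\}_{j-1}\otimes P$. A $G_F$-invariant element of $\sB_{n+2}$ killed by $\delta$ defines an extension of $\Q$ by $\Sym^nh_1(E)(1)$.
\item[Generation:] Every extension is obtained in this way.
\item[Concentration in degree one:] Goncharov's complex
$$\sB(n+2):\quad\sB_{n+2}\to\sB_{n+1}\otimes J\to\sB_n\otimes\Lambda^2J\to\cdots\to J\otimes\Lambda^{n+1}J\to\Lambda^{n+2}J,$$
placed in degrees $1,\dots,n+3$, has no cohomology outside degree one.
\end{description}

In this paper we establish this picture in the $\ell$-adic realization, for every $E$ and every $n$. The groups $\sB_j$ are defined in Section \ref{groups} by Zagier's inductive procedure. A function field has no archimedean places, so the regulators in that procedure are the residues at the poles of the $j$-invariant, which are Bernoulli polynomials. The classes $\pol_n(D)$ are the values of the $\ell$-adic polylogarithm on divisors $D$ (Section \ref{realization}).

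\begin{thm}\label{A}
Let $n\geq1$. Every class in $H^1(F,\Sym^nV(1))$ with rational residues equals $\pol_n(D)$ for some $F$-rational divisor $D$ on $E$ with coefficients in $\Q$. These classes span $H^1(F,\Sym^nV(1))$. Thus {\bf Generation} holds $\ell$-adically.
\end{thm}

\begin{thm}\label{B}
For every $n\geq1$ the complexes $\sB(n+2)$ and $\sB(n+2)^{G_F}$ satisfy {\bf Concentration in degree one}, and
$$H^1\big(\sB(n+2)^{G_F}\big)\otimes\Q_\ell\cong H^1(F,\Sym^nV(1)).$$
\end{thm}

Both results come from a complete determination of the groups $\sB_j$. Put $R_2=\Fb^*\otimes\Q$, and for $j\geq3$ let $R_j$ be the space of all possible rational residues in weight $j$ over $\Fb$ (Section \ref{notation}).

\begin{thm}\label{C}
For every $n\geq0$ there is a $G_F$-equivariant exact sequence
$$0\to\bigoplus_{j=2}^{n+2}R_j\otimes\Sym^{n+2-j}J\to\sB_{n+2}\to\Sym^{n+2}J\to0 .$$
On the outer terms $\delta$ is the Koszul differential.
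\end{thm}

These theorems are unconditional, but they fall short of the original conjecture in two respects. We prove nothing over number fields. And for $n\geq2$ we can lift our classes to the higher Chow groups $CH^{n+1}(E^n,n+1)\otimes\Q$ only if the $\ell$-adic regulator is injective for the lower symmetric powers (Proposition \ref{motivic}). So over function fields the motivic generation statement is reduced to injectivity of the regulator.

For $n=1$ Theorem \ref{A} was essentially known. Goncharov and Levin \cite{GL} express $K_2(E)$ through the elliptic dilogarithm over any field. Kondo and Yasuda (\cite{KY}, \cite{KY2}) show, using Drinfeld modular curves, that $K_2(E)\otimes\Q$ has arbitrary residues; see also P\'al \cite{Pal}. For $n\geq2$ the only earlier general source of admissible divisors known to us is torsion points, which give Beilinson's Eisenstein symbols \cite{Be}. Their residues were computed by Beilinson and by Schappacher and Scholl \cite{SS}. These classes come from modular curves, so they cannot separate two places lying over the same cusps. A general $E$ therefore requires points of infinite order.

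The proof of Theorem \ref{C} is by duality. An obstruction to it is a family of polynomials on $J$, one for each place, satisfying a reciprocity law. We evaluate that law at a sum of $2n+1$ general quadratic points, chosen so that all the places which contribute are rational over one large finite field. Each monomial involves at most $n$ of the points, so any two monomials leave one point free. By the Lang--Weil estimate the terms are then almost orthogonal, and they cannot cancel. The restriction to split divisors is borrowed from index calculus. The passage from approximate orthogonality to exact vanishing is in the spirit of Garland \cite{Ga}.

Section 2 defines the complexes and computes the residues of the polylogarithm. Section 3 analyses the reciprocity law. Section 4 deduces the three theorems and discusses motivic cohomology.

\section{The Polylogarithmic Complexes}

\subsection{Some Notation}\label{notation}

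We write $S^aM$ for the symmetric tensors in $M^{\otimes a}$. In characteristic zero this is $\Sym^aM$, and it is spanned by the tensors $m^{\otimes a}$.

Let $\F\subset\Fb$ be the algebraic closure of $\F_p$. A {\it geometric field} is a finite extension $L$ of $F\F$ inside $\Fb$. We denote by $C_L$ its smooth projective curve over $\F$, and put $G_L=\mathrm{Gal}(\Fb/L)$. Each place $w$ of $\Fb$ is normalized so that $w(F^*)=\Z$. A $\Q$-valued function $\varphi$ on these places is {\it smooth} if it comes from a finitely supported function on some $C_L$. In that case
$$\int\varphi\,dw=\frac1{[L:F\F]}\sum_{y\in C_L}e(y/F)\,\varphi(y)$$
does not depend on $L$. Since $\mathrm{Pic}^0(C_L)$ is a torsion group, $u\mapsto(w\mapsto w(u))$ identifies $R_2=\Fb^*\otimes\Q$ with the smooth functions of integral zero.

Call $w$ a {\it Tate place} if $d_w=-w(j_E)$ is positive. An {\it orientation} of $w$ is a choice of one of the two Tate uniformizations $\mathbb G_m/q_w^{\Z}\cong E$ at $w$. If $z$ uniformizes $P$, put $t_w(P)=w(z)/d_w\in\Q/\Z$. For $j\geq3$, let $R_j$ be the space of smooth functions on oriented Tate places which are multiplied by $(-1)^j$ when the orientation is reversed. Thus $\dim R_j^{G_F}$ is the number of places of $F$ where the reduction is potentially multiplicative ($j$ even) or split multiplicative ($j$ odd).

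Let $B_j$ be the periodic Bernoulli function. For $P\neq0$ define
$$b_j(P)(w)=\frac{d_w}{j}B_j(t_w(P))\quad(j\geq3),\qquad b_2(P)(w)=\lambda_w(P).$$
Here $\lambda_w$ is the N\'eron function \cite[Ch.~VI]{Si}. At a place of potentially good reduction it is the order of contact of $P$ with the zero section of a smooth model. At a Tate place
\begin{equation}\label{neron}
\lambda_w(P)=\tfrac12d_wB_2(t_w(P))+w(1-z),\qquad0\leq w(z)<d_w .
\end{equation}
We have $b_j(P)\in R_j$ for $j\geq3$. The function $b_2(P)$ is smooth, and its integral is the canonical height, a quadratic form on $J$. We extend the $b_j$ linearly to divisors, which always have coefficients in $\Q$.

Fix an integer $c>1$ prime to $6p\ell$, and put
$$\alpha=c^2[0]-\sum_{T\in E[c]}[T]=\sum_{T\in E[c]}e_T[T].$$
By \cite[Prop.~1.3]{Ka} there is a function $\theta\in F(E)^*$ with divisor $\alpha$ which equals its own norm under multiplication by $\ell$. Writing $*$ for convolution of divisors, we have for $P\notin E[c]$
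\begin{equation}\label{smooth}
b_2(\alpha*[P])(w)=w(\theta(P)),\qquad b_j(\alpha*[P])(w)=d_w\,\beta_j(t_w(P))\quad(j\geq3),
\end{equation}
where $\beta_j(t)=\big(c^2B_j(t)-c^{2-j}B_j(ct)\big)/j$. The second formula is the distribution relation for $B_j$. The two sides of the first are N\'eron functions of the same divisor, so they differ by a constant. Both are unchanged by summation over the $\ell^2$ points $Q$ with $\ell Q=P$, so the constant is zero.

\subsection{The Groups $\sB_j$}\label{groups}

\begin{defn}
Put $\sB_0=\Q$, $\{P\}_0=1$ and $\sB_1=J$, $\{P\}_1=P$. For $r\geq2$ define $\delta:\Q[E(\Fb)-\{0\}]\to\sB_{r-1}\otimes J$ by $\delta[P]=\{P\}_{r-1}\otimes P$. Put
$$\sB_r=\Q[E(\Fb)-\{0\}]\big/(\ker\delta\cap\ker b_r),$$
and let $\{P\}_r$ be the class of $[P]$. The differential of $\sB(r)$ sends $\{P\}_j\otimes\omega$ to $\{P\}_{j-1}\otimes P\wedge\omega$.
\end{defn}

The {\it moments} of $D=\sum n_P[P]$ in weight $r$ are
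$$\mu_0(D)=\sum n_PP^{\otimes r},\qquad\mu_j(D)=\sum n_P\,b_j(P)\otimes P^{\otimes(r-j)}\quad(2\leq j\leq r).$$
By induction on $r$, we have $\delta D=0$ if and only if all moments other than $\mu_r=b_r$ vanish. Hence $D$ is zero in $\sB_r$ if and only if all its moments vanish. In terms of moments, $\delta$ forgets $\mu_r$ and applies the inclusions $S^aJ\subset S^{a-1}J\otimes J$ to the others.

If $\mu_0(D)=0$, contraction with the height pairing shows that $\mu_2(D)$ lies in $R_2\otimes S^{r-2}J$. So the moments give an injection
\begin{equation}\label{inj}
\ker(\sB_r\to S^rJ)\hookrightarrow\bigoplus_{j=2}^rR_j\otimes S^{r-j}J .
\end{equation}
The map $\sB_r\to S^rJ$ is clearly onto. Theorem \ref{C} therefore amounts to the surjectivity of \eqref{inj}. Note that $\mu_0(\alpha*D)=0$ for every $D$, because $\alpha$ has degree zero and torsion support.

\subsection{The $\ell$-adic Realization}\label{realization}

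For a finite extension $L/F$ we write $H^1(L,-)$ for the direct limit of the groups $H^1(U,-)$ over the smooth curves $U$ with function field $L$. An oriented Tate place gives a quotient $\tau_w:V\to\Q_\ell$, which sends a compatible system of $\ell$-power roots of $q_w$ to $1$. After enlarging $L$ so that the reduction is split multiplicative, we define
$$\res_w:H^1(L,S^aV(1))\xrightarrow{\ \tau_w^{\otimes a}\ }H^1(L_w,\Q_\ell(1))\xrightarrow{\ w\ }\Q_\ell .$$

\begin{lem}\label{weights}
For $a\geq1$ the residues give an isomorphism $H^1(L,S^aV(1))\cong R_{a+2}^{G_L}\otimes\Q_\ell$.
\end{lem}

\begin{proof}
Suppose $E$ has good reduction on $U$, and let $\iota:\bar U\to\bar C$ be the compactification of $U$ over $\F$. The sheaf $W=S^aV(1)$ is pure of weight $-a-2$. By \cite[3.2.3]{D}, $H^i(\bar C,\iota_*W)$ is pure of weight $i-a-2$, which is nonzero for $i\leq2$. Hence
$$H^1(U,W)=H^1(\bar U,W)^{\Fr}=\Big(\bigoplus_{x\notin\bar U}(S^aV)_{I_x}\Big)^{\Fr}.$$
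At a place of potentially good reduction the inertia coinvariants have weight $-a$, and contribute nothing. At a Tate place they are the coinvariants of the quotient $\tau_w^{\otimes a}$, on which the decomposition group acts by the $a$-th power of the orientation character.
\end{proof}

Let $P\in E(L)-E[c]$, and let $T_P$ be the $\ell$-adic Tate module of the 1-motive $[\Z\to E]$, $1\mapsto P$. Thus
$$T_P/\ell^r=\{(Q,a):\ell^rQ=aP\}/\Z(P,\ell^r).$$
On the finite \'etale $L$-scheme $\{Q:\ell^rQ=P\}$, multiply the Kummer class of $\theta(Q)$ by $(Q,1)^{\otimes n}$, and corestrict to $L$. By the norm relation for $\theta$ these classes are compatible as $r$ varies. Their limit is
$$\pol_n(P)\in H^1(L,S^nT_P(1)\otimes\Q).$$
Kings \cite{Ki} proved that this construction gives the $\ell$-adic elliptic polylogarithm with residue $\alpha$.

For a finite-dimensional subspace $\Lambda\subset E(L)\otimes\Q$, let $0\to V\to\sK_\Lambda\to\Lambda\otimes\Q_\ell\to0$ be the realization of the isogeny 1-motive $[\Lambda\to E]$. Each $T_P$ with $P\in\Lambda$ maps to $\sK_\Lambda$. So a divisor $D$ disjoint from $E[c]$ has a class $\pol_n(D)\in H^1(L,S^n\sK_\Lambda(1))$, for $L$ and $\Lambda$ large enough.

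Filter $S^n\sK_\Lambda(1)$ by the number of factors in $V$. Then
$$\gr^a=S^aV(1)\otimes S^{n-a}\Lambda,\qquad\Fil^n=S^nV(1).$$
No $\gr^a$ has Galois invariants, so the groups $H^1(L,\Fil^a)$ are subgroups of $H^1(L,S^n\sK_\Lambda(1))$. This gives a meaning to the equality in Theorem \ref{A}.

\begin{prop}\label{residue}
Let $n\geq1$, and suppose $\delta(\alpha*D)=0$ in weight $n+2$. Then $\pol_n(D)$ lies in $H^1(L,S^nV(1))$, and its residue is $b_{n+2}(\alpha*D)$.
\end{prop}

\begin{proof}
We may assume that the reduction is split at all Tate places of $L$. At such a place, $\sK_\Lambda/\Q_\ell(1)$ is spanned by the pairs $(P,z)$ with $z$ uniformizing $P$. Extend $\tau_w$ to $\sK_\Lambda$ by $\tau_w(P,z)=w(z)/d_w$. Apply $\tau_w$ to $a$ factors, project the others to $\Lambda\otimes\Q_\ell$, and take the valuation. This gives
$$\rho^a_w:H^1(L,S^n\sK_\Lambda(1))\to S^{n-a}\Lambda\otimes\Q_\ell .$$
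On $H^1(L,\Fil^a)$ it is the residue of the image in $\gr^a$. We claim that for $a\geq1$
\begin{equation}\label{rho}
\rho_w^a(\pol_n(P))=d_w\,\beta_{a+2}(t_w(P))\,P^{\otimes(n-a)}.
\end{equation}

This is the usual computation with Bernoulli measures. By definition the coefficient of $P^{\otimes(n-a)}$ on the left is the $\ell$-adic limit of
$$\sum_{\ell^rQ=P}w(\theta(Q))\,u(Q)^a,\qquad u(Q)=\ell^rt_w(Q)\in[0,\ell^r).$$
Here $u$ runs through the $\ell^r$ numbers of that interval which are congruent to $t_w(P)$ modulo $\Z$, and the points $Q$ with given $u$ form a coset of the $\ell^r$-th roots of unity. Put $\nu_j(u)=\ell^{r(j-1)}\beta_j(u/\ell^r)$. By \eqref{neron} and \eqref{smooth}, the sum of $w(\theta(Q))$ over the coset is $d_w\nu_2(u)$ plus a contribution from the terms $w(1-z)$. That contribution takes finitely many values as $r$ varies, and it occurs only when $cu\in\ell^r\Z$. So it disappears in the limit. Expanding $B_j(x)=x^j-\frac j2x^{j-1}+\cdots$ gives
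$$\nu_j(u)\equiv u^{j-1}\Big(c\Big\lfloor\frac{cu}{\ell^r}\Big\rfloor+\frac{c-c^2}2\Big)\pmod{\ell^{r-O(1)}}.$$
Hence $u^a\nu_2(u)\equiv\nu_{a+2}(u)$. The distribution relation gives $\sum_u\nu_{a+2}(u)=\beta_{a+2}(t_w(P))$, and \eqref{rho} follows.

The image of $\pol_n(D)$ in $H^1(L,\gr^0)$ is the Kummer class of $\mu_2(\alpha*D)$, which is zero. Suppose that $\pol_n(D)\in H^1(L,\Fil^a)$ with $1\leq a\leq n$. By \eqref{rho}, its image in $H^1(L,\gr^a)$ has residue $\mu_{a+2}(\alpha*D)$. If $a<n$ this vanishes, so $\pol_n(D)\in H^1(L,\Fil^{a+1})$ by Lemma \ref{weights}. When $a=n$ we obtain the proposition.
\end{proof}

\section{A General Computation with Places}

In this section $n\geq1$, and $K$ is a geometric field over which $E$ is semistable and $E[c]$ is rational. Put $C=C_K$. Let $\Sigma\subset C$ be the set of points of bad reduction, and let $C^\circ=C-\Sigma$. We orient each point of $\Sigma$, and with it all the places above it.

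Suppose that for $2\leq j\leq n+2$ we are given homogeneous polynomials $p_{j,w}:J\to\Q$ of degree $n+2-j$. Here $w$ runs over all places of $\Fb$ if $j=2$, and over the places above $\Sigma$ if $j\geq3$. Suppose that $p_{j,\sigma w}(\sigma P)=p_{j,w}(P)$ for all $\sigma\in G_K$. Then $p_{j,w}(P)$ depends only on the restriction of $w$ to $K(P)$. The {\it reciprocity law} is the identity
\begin{equation}\label{law}
\int w(\theta(P))\,p_{2,w}(P)\,dw+\sum_{j=3}^{n+2}\int_{w|\Sigma}d_w\,\beta_j(t_w(P))\,p_{j,w}(P)\,dw=0
\end{equation}
for all $P\in E(\Fb)-E[c]$. The whole section is devoted to the following result.

\begin{prop}\label{key}
Assume \eqref{law}, and let $R\in E(K)$. Then $p_{2,w}(R)$ takes one and the same value at all places $w$ not lying above some finite subset of $C$.
\end{prop}

If $R$ is torsion there is nothing to prove. We therefore fix $R$ of infinite order, and put $m=2n+1$ and $[m]=\{1,\dots,m\}$.

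\subsection{Some Curves}

Let $\sE\to C$ be the minimal Weierstrass model. It is a double cover of the bundle of lines $\PP(\sV)$ in a rank two vector bundle $\sV$ on $C$. Twist $\sV$ by a line bundle so that $S=H^0(C,\sV)$ satisfies
\begin{equation}\label{ample}
S\to H^0(\Delta,\sV)\ \text{ is onto for every effective divisor $\Delta$ of degree at most $6$.}
\end{equation}
We regard $S$ as an affine space over $\F$, and ``general'' means outside a proper closed subset. A general $s\in S$ vanishes nowhere, so it defines a section of $\PP(\sV)$. We say that $s$ {\it passes through} $z\in\sE_x$ if $s(x)$ lies in the line determined by $z$.

For $I\subset[m]$, let $X_I$ be the variety of triples $(s_I,x,z_I)$, where $x\in C^\circ$ and, for each $i\in I$, the section $s_i\in S$ passes through $z_i\in\sE_x$. Let $X_I^{(2)}$ be the open subset $x\neq x'$ of $X_I\times_{S^I}X_I$. By \eqref{ample} both are vector bundles over irreducible varieties. Denote the fibre of $X_I\to S^I$ by $\Gamma(s_I)$.

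For $s=(s_1,\dots,s_m)\in S^m$, choose points $P_i\in E(\Fb)$ above the $s_i$, and put
$$P=R+P_1+\dots+P_m .$$

\begin{lem}\label{general}
The following hold for general $s$.
\begin{enumerate}
\item[(a)] Each $\Gamma(s_I)$ is an irreducible curve, generically \'etale of degree $2^{|I|}$ over $C$. So $K(P_1,\dots,P_m)$ is Galois over $K$, and its group consists of all sign changes of the $P_i$.
\item[(b)] For $w$ above $x\in\Sigma$, the numbers $t_w(P)$ and $w(\theta(P))$ depend only on $x$, and not on $w$ or $s$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The curve $\Gamma(s_I)$ is finite and flat over $C^\circ$. It is generically \'etale because $E\to E/\pm1$ is separable. Since $X_I^{(2)}$ is irreducible, so is the square of the generic fibre of $X_I\to S^I$. Hence that fibre is geometrically irreducible.

(b) The $P_i$ are unramified at $x$, and they reduce to general points of the identity component of the N\'eron model. So $P$ reduces to a general point of the component which contains $R$.
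\end{proof}

\subsection{The Zeros and Their Monodromy}

For $T\in E[c]$, let $Z_T(s)\subset\Gamma(s)$ be the subscheme on which $R(x)+\sum z_i=T(x)$. We call its points {\it zeros of type $T$}. Over $C^\circ$ the divisor of $\theta(P)$ is $\sum e_TZ_T(s)$.

To describe the zeros, fix general $s_1,\dots,s_{m-1}$, and put $Q_T=T-R-\sum_{i<m}P_i$. If $\sigma$ is a sign change, then $\sigma Q_T=\pm Q_{T'}$ holds only when $\sigma=1$, $T=T'$ and the sign is $+$. Indeed, if the difference of the two sides involves some $P_i$, it is nonzero, because the reductions of the $P_i$ at a given point of $C^\circ$ are general. Otherwise the difference is $T-T'$ or $T+T'-2R$, and $R$ has infinite order.

It follows that the $Q_T$ map $\Gamma(s_{[m-1]})$ birationally to distinct irreducible curves $\Gamma'_T\subset\PP(\sV)$. None of them is a section, and none lies in the branch locus. Let $\Gamma'=\bigcup\Gamma'_T$. Remove a finite set from $\Gamma'$ to obtain a curve $\Gamma''$ which is \'etale over $C^\circ$, misses the branch locus, and is isomorphic to its preimage under the $Q_T$. If $s_m$ vanishes nowhere and meets $\Gamma'$ only in $\Gamma''$, then
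$$Z_T(s)\cong s_m\cap\Gamma'_T ,$$
and $\Gamma(s)$ is \'etale over $C$ at these points.

By \eqref{ample}, contact of order at least $i\leq3$ with $\Gamma''$ at a given point imposes $i$ independent linear conditions on $s_m$. So a general $s_m$ meets $\Gamma'$ transversally, and only in $\Gamma''$. Distinct zeros then lie over distinct points of $C$. There are at least two zeros of each type, since some nowhere vanishing section passes through two given general points of $\Gamma'_T$.

Choose a dense open set $U\subset S^m$ on which these statements and Lemma \ref{general} hold, and over which the $Z_T$ are finite \'etale. Let $Y\to U$ be the cover which orders the zeros of each type. It is a torsor under a product of symmetric groups. On $Y$ the zeros carry labels $a,b,\dots$, and we put $e_a=e_T$ if $a$ has type $T$. For $a\neq b$ there are projections
$$\pi_I:Y\to S^I,\qquad\pi_I^a:Y\to X_I,\qquad\pi_I^{ab}:Y\to X_I^{(2)}.$$

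\begin{lem}\label{monodromy}
The variety $Y$ is irreducible. For $I\neq[m]$, the maps $\pi_I$, $\pi_I^a$ and $\pi_I^{ab}$ are dominant and have geometrically irreducible generic fibres.
\end{lem}

\begin{proof}
By symmetry we may assume $m\notin I$. The maps
$$X^{(2)}_{[m-1]}\to X_I^{(2)}\to X_I\to S^I$$
have geometrically irreducible generic fibres, by \eqref{ample} and Lemma \ref{general}(a). So it suffices to treat $\pi^{ab}_{[m-1]}$.

Consider the tuples $s$ together with two zeros, of the types of $a$ and $b$, lying over distinct points $x,x'$ of $C^\circ$. They form a vector bundle over $X^{(2)}_{[m-1]}$, of the same dimension as $S^m$. Its fibre is the space $S'\subset S$ of sections $s_m$ through two given points of $\Gamma'$. Every component of $Y$ dominates this bundle. Over a geometric generic point of $X^{(2)}_{[m-1]}$, the fibre of $Y$ is the cover of a dense open subset of $S'$ which orders the remaining points of each $s_m\cap\Gamma'_T$. We must show that its monodromy group is the full product of symmetric groups. We use the standard method (compare \cite{H}), after removing from $\Gamma''$ the points above $x$ and $x'$.

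The group is doubly transitive on the remaining points of each type. Indeed, the triples $(y,y',s_m)$, with $y,y'\in\Gamma''\cap\Gamma'_T$ over distinct points of $C$ and $s_m\in S'$ passing through both, form an irreducible variety by \eqref{ample}.

Now consider the pairs $(y,s_m)$ with $s_m\in S'$ tangent to $\Gamma''\cap\Gamma'_T$ at $y$. They form an irreducible variety of dimension $\dim S'-1$. By \eqref{ample}, each of the following happens only in smaller dimension: contact of order three; a second tangency on $\Gamma''$; a tangency at one of the two given points; passage through another point of $\Gamma'-\Gamma''$; vanishing of $s_m$ somewhere. So for some nowhere vanishing $s_m\in S'$, the remaining intersection lies in $\Gamma''$ and is reduced except for one double point on $\Gamma'_T$. Near this $s_m$ the remaining intersection is finite, flat and generically \'etale over $S'$, and its total space is smooth. The local monodromy therefore contains the transposition of two zeros of type $T$. By double transitivity the group contains all such transpositions.
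\end{proof}

\subsection{The Second Moment}

Shrink $U$ so that every nonempty fibre of each map in Lemma \ref{monodromy} is irreducible of the generic dimension. All these varieties and maps are defined over a finite field. Let $\F_q$ be a large extension of it, and give $\Omega=Y(\F_q)$ the uniform probability measure. By the Lang--Weil theorem \cite{LW}, a nonempty fibre of dimension $d$ over an $\F_q$-point has $q^d(1+O(q^{-1/2}))$ rational points, uniformly in $q$ and in the point.

Let $A_I\subset L^2(\Omega)$ be the space of real functions which factor through $\pi_I$, and let $A_I^a\supset A_I$ be the space of those which factor through $\pi_I^a$. Let $\mathbf E_I$ and $\mathbf E_I^a$ be the orthogonal projections onto them.

\begin{lem}\label{indep}
There is $\varepsilon=O(q^{-1/4})$ such that, for $I\cup I'\neq[m]$ and $a\neq b$,
$$|\langle u,v\rangle-\langle\mathbf Eu,\mathbf Ev\rangle|\leq\varepsilon\|u\|\,\|v\|$$
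in each of the following cases:
\begin{enumerate}
\item[(i)] $u\in A_I$, $v\in A_{I'}$ and $\mathbf E=\mathbf E_{I\cap I'}$;
\item[(ii)] $u\in A^a_I$, $v\in A^a_{I'}$ and $\mathbf E=\mathbf E^a_{I\cap I'}$;
\item[(iii)] $u\in A^a_I$, $v\in A^b_I$ and $\mathbf E=\mathbf E_I$.
\end{enumerate}
\end{lem}

\begin{proof}
In each case $u$ and $v$ are functions on varieties $Y_1$ and $Y_2$ over a variety $Y_0$, and $\mathbf E$ is the conditional expectation given the point of $Y_0$. The map from $Y$ to $Y_1\times_{Y_0}Y_2$ is $\pi_{I\cup I'}$, $\pi^a_{I\cup I'}$ or $\pi_I^{ab}$. Its target has dimension $\dim Y_1+\dim Y_2-\dim Y_0$.

Condition on a point $y_0$, and let $N(\cdot)$ denote the number of points of $\Omega$ in a fibre. The joint law of $(y_1,y_2)$ has density
$$\rho=\frac{N(y_1,y_2)\,N(y_0)}{N(y_1)\,N(y_2)}\leq1+O(q^{-1/2})$$
with respect to the product of its marginals. Since $\rho\geq0$ has mean one, the mean of $(\rho-1)^2$ is at most $\sup\rho-1=O(q^{-1/2})$. Apply the Cauchy--Schwarz inequality, first for fixed $y_0$ and then to the average over $y_0$.
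\end{proof}

Estimates of this kind also underlie Tao's algebraic regularity lemma \cite{T}.

\begin{proof}[Proof of Proposition \ref{key}]
Since $p_{2,w}$ has degree $n$, we have
\begin{equation}\label{expand}
p_{2,w}(P)=\sum_{|I|\leq n}f_I,\qquad f_I=\sum_{I'\subset I}(-1)^{|I-I'|}\,p_{2,w}\Big(R+\sum_{i\in I'}P_i\Big).
\end{equation}
Suppose that $w$ lies over $x\in C^\circ$, and that each $P_i$ reduces to a point $z_i\neq-z_i$. Then $(s_I,x,z_I)$ determines $(w,(P_i)_{i\in I})$ up to the action of $G_K$. So $f_I$ is a function of this point of $X_I$. We write $f_I^a=f_I\circ\pi_I^a$.

Expand all the $p_{j,w}(P)$ in this way, and evaluate \eqref{law} at $P$. By Lemma \ref{general}, the places above $\Sigma$ contribute a sum of functions of the $s_I$ with $|I|\leq n$. The other places contribute only at the zeros, which are simple. Hence on $\Omega$
\begin{equation}\label{relation}
\sum_ae_a\sum_{|I|\leq n}f_I^a\ \in\ \sum_{|I|\leq n}A_I .
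\end{equation}

We rewrite this in the manner of the Efron--Stein decomposition \cite{ES}. Fix a label $a$, and proceed by descending induction on $|I|$. Replace the $I$-th term by its component orthogonal to $A_I+\sum_{I'\subsetneq I}A^a_{I'}$. Write the remainder as an element of $A_I$ plus elements of the $A^a_{I'}$, and add the latter to the terms indexed by the $I'$. We obtain functions $u_I$ on $\pi_I^a(\Omega)$ and $h_I$ on $\pi_I(\Omega)$ such that $u_I^a=u_I\circ\pi^a_I$ is orthogonal to $A_I$ and to all $A^a_{I'}$ with $I'\subsetneq I$, and
\begin{equation}\label{decomp}
\sum_{|I|\leq n}f_I(s_I,x,z_I)=\sum_{|I|\leq n}u_I(s_I,x,z_I)+\sum_{|I|\leq n}h_I(s_I).
\end{equation}
Each step is an identity on a single set $\pi_I^a(\Omega)$. So \eqref{decomp} holds at every point $(s,x,z)$ of $X_{[m]}$ whose projections lie in these sets for $|I|\leq n$, whether or not $(x,z)$ is a zero.

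The symmetric groups act on $\Omega$ without changing $s$. So we may use the same functions $u_I,h_I$ for all labels of one type. Now \eqref{relation} becomes
\begin{equation}\label{zero}
\sum_a\sum_{|I|\leq n}e_au_I^a+\sum_{|I|\leq n}v_I=0,\qquad v_I\in A_I .
\end{equation}
By the same procedure we may take $v_I$ orthogonal to $A_{I'}$ for all $I'\subsetneq I$.

We claim that any two terms of \eqref{zero} have inner product at most $O(\sqrt\varepsilon)$ times the product of their norms. For $v_I$ and $v_{I'}$ this follows from Lemma \ref{indep}(i), and for $u_I^a$ and $u_{I'}^a$ from (ii). For the other pairs put $I''=I\cup I'$. It is a proper subset of $[m]$ because $m>2n$. Choose a label $a'\neq a$ of the same type as $a$. By symmetry $\mathbf E_{I''}u_I^a=\mathbf E_{I''}u_I^{a'}$. Apply (iii) to $I''$ and then to $I$, using $\mathbf E_Iu_I^a=0$:
$$\|\mathbf E_{I''}u_I^a\|^2\leq|\langle u_I^a,u_I^{a'}\rangle|+\varepsilon\|u_I^a\|^2\leq2\varepsilon\|u_I^a\|^2 .$$
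This proves the claim for $u_I^a$ and $v_{I'}$. Together with (iii) for $I''$, it proves the claim for $u_I^a$ and $u_{I'}^b$ when $a\neq b$.

The number of terms in \eqref{zero} does not depend on $q$. Taking the square of the norm, we see that for large $q$ every term vanishes. Since $e_a\neq0$, all the $u_I$ are zero. So the left side of \eqref{decomp} depends only on $s$.

For large $q$, the set $\pi_I^a(\Omega)$ contains all $\F_q$-points of the dense constructible set $\pi_I^a(Y)$. Moreover, any finitely many $\F$-points are rational over some large $\F_q$. Hence there is a dense open set $X^\circ\subset X_{[m]}$ on which $p_{2,w}(R+\sum P_i)$ depends only on $s$.

Finally, apply this to $\nu R$ for $\nu=1,\dots,n+1$, and intersect the resulting open sets. Choose a general $s$. The intersection contains all but finitely many points of the irreducible curve $\Gamma(s)$. The $n$-th difference of $p_{2,w}(\nu R+\sum P_i)$ with respect to $\nu$ is $n!\,p_{2,w}(R)$, and this is therefore constant on those points.
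\end{proof}

\section{Generation, and the Cohomology of the Complexes}

\subsection{Divisors with Prescribed Moments}

\begin{lem}\label{span}
For each $j\geq2$, the elements $b_j(\alpha*[Q])$ with $Q\in E(\Fb)-E[c]$ span $R_j$.
\end{lem}

\begin{proof}
The function $\theta$ has simple poles, so it is separable and takes all but finitely many values in $\Fb$. This settles $j=2$.

Let $j\geq3$. The continuous function $\beta_j$ has a nonzero first Fourier coefficient. So $\beta_j(t)\neq\beta_j(0)$ for some $t\in\Q/\Z$ of order $N$ prime to $p$. Let $L$ be any geometric field over which $E$ is semistable and $E[N]$ is rational, and let $y\in C_L$ be an oriented Tate place. Choose $T\in E[N]$ with $t_y(T)=t$, and $h\in L(E)$ with divisor $N[T]-N[0]$. Note that $h$ is separable.

By weak approximation, choose $u\in L$ very close to $0$ at $y$ and very close to $\infty$ at the other Tate places of $L$. Choose $u'\in L$ very close to $\infty$ at all of them. We may avoid any finite set of values, so there are $Q,Q'\in E(\Fb)-E[c]$ with $h(Q)=u$ and $h(Q')=u'$. Then $t_w(Q)=t$ above $y$, $t_w(Q)=0$ at the other Tate places, and $t_w(Q')=0$ everywhere. By \eqref{smooth}, $b_j(\alpha*([Q]-[Q']))$ is a nonzero multiple of the characteristic function of $y$. Such functions span $R_j$.
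\end{proof}

\begin{thm}\label{moments}
For every $n\geq0$ the map
$$\Q[E(\Fb)-E[c]]\to\bigoplus_{j=2}^{n+2}R_j\otimes S^{n+2-j}J,\qquad D\mapsto\big(\mu_j(\alpha*D)\big)_j,$$
is surjective.
\end{thm}

\begin{proof}
For $n=0$ this is Lemma \ref{span}, so let $n\geq1$. The cokernel is a discrete Galois module over $\Q$. If it is nonzero, averaging gives a nonzero linear form $\psi=(\psi_j)$ on it which is invariant under $G_K$, for some geometric field $K$. We may take $K$ as in Section 3. Again by averaging, extend $\psi_2$ invariantly from $R_2\otimes S^nJ$ to the tensor product of all smooth functions with $S^nJ$.

Let $L\supset K$ be a geometric field, let $P\in E(L)$, and let $w$ lie above $y\in C_L$. Writing $1_y$ for the characteristic function of $y$, put
$$p_{j,w}(P)=\psi_j\big(1_y\otimes P^{\otimes(n+2-j)}\big)\Big/\int1_y\,dw .$$
This does not depend on $L$, since the places above $y$ in a Galois extension of $L$ are conjugate. So the $p_{j,w}$ are equivariant homogeneous polynomials on $J$, and
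$$\psi_j\big(\varphi\otimes P^{\otimes(n+2-j)}\big)=\int\varphi(w)\,p_{j,w}(P)\,dw .$$
By \eqref{smooth}, the vanishing of $\psi$ on the image of our map is exactly the reciprocity law \eqref{law}.

Apply Proposition \ref{key} over every such $L$. On a finite-dimensional subspace of $J$, a polynomial of degree $n$ is determined by finitely many of its values. So there is a polynomial $p_\infty$ on $J$ such that, on each finite-dimensional subspace, $p_{2,w}=p_\infty$ for all $w$ not above some finite subset of $C$. By the product formula we may subtract $p_\infty$ from every $p_{2,w}$, without changing \eqref{law} or the values of $\psi_2$ on $R_2\otimes S^nJ$. Thus we may assume $p_\infty=0$.

Now let $Q\notin E[c]$ and $R$ be points of some $E(L)$, and let $\Lambda=\Z Q+\Z R$. For $P\in\Lambda$, only the places above a fixed finite subset of $C_L$ contribute to \eqref{law}. At each $y$ in this subset, the quotient of $E(L_y)$ by any congruence subgroup is torsion, because the residue field is $\F$. So for a suitable $N\geq1$ the coset $Q+N\Lambda$ misses $E[c]$, and at all these places $w(\theta(P))$ and $t_w(P)$ are constant on it. Then \eqref{law} reads
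$$\sum_{j=2}^{n+2}\psi_j\big(b_j(\alpha*[Q])\otimes P^{\otimes(n+2-j)}\big)=0\qquad(P\in Q+N\Lambda).$$
The left side is a polynomial in $P$, and the coset is Zariski dense in $\Lambda\otimes\Q$. So each homogeneous part vanishes on $\Lambda\otimes\Q$, and in particular at $R$. Since $Q$ and $R$ were arbitrary, Lemma \ref{span} gives $\psi=0$, a contradiction.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{C}]
Since $\mu_0(\alpha*D)=0$, Theorem \ref{moments} shows that \eqref{inj} is onto. The description of $\delta$ was given in Section \ref{groups}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mathrm{Kos}(a)$ be the complex $S^aJ\to S^{a-1}J\otimes J\to\dots\to\Lambda^aJ$, beginning in degree one. It is acyclic for $a>0$. Theorem \ref{C} gives an exact sequence of complexes
$$0\to\bigoplus_{j=2}^{n+2}R_j\otimes\mathrm{Kos}(n+2-j)\to\sB(n+2)\to\mathrm{Kos}(n+2)\to0 .$$
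So the only cohomology of $\sB(n+2)$ is $R_{n+2}$, in degree one. Taking $G_F$-invariants is exact on discrete Galois modules over $\Q$. Lemma \ref{weights} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\xi$ be a class with residue $\varphi\in R_{n+2}^{G_F}$. By Theorem \ref{moments} there is a divisor $D$ such that $b_{n+2}(\alpha*D)=\varphi$ and all other moments of $\alpha*D$ vanish. Averaging over its conjugates, we may take $D$ to be $F$-rational. By Proposition \ref{residue} and Lemma \ref{weights}, $\pol_n(D)=\xi$. The same lemma shows that such classes $\xi$ span.
\end{proof}

\subsection{The Relation with Motivic Cohomology}

For a finite separable extension $L/F$ put
$$H^1_{\mathcal M}(L,S^ah_1(E)(1))=CH^{a+1}(E^a_L,a+1)_{\rm sgn}\otimes\Q .$$
Let $(\mathrm I_a)$ be the statement that the $\ell$-adic regulator is injective on $H^1_{\mathcal M}(L,S^ah_1(E)(1))\otimes\Q_\ell$ for all $L$. It is expected to hold for every $a$, and it is clear for $a=0$.

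\begin{prop}\label{motivic}
Let $n\geq1$, and assume $(\mathrm I_a)$ for $1\leq a<n$. Then the classes of Theorem \ref{A} come from values of the motivic polylogarithm in $H^1_{\mathcal M}(F,S^nh_1(E)(1))$. If $(\mathrm I_n)$ holds as well, these values generate that group, and it is isomorphic to $R_{n+2}^{G_F}$.
\end{prop}

\begin{proof}
Huber and Kings \cite{HK} construct the polylogarithm with residue $\alpha$ in the triangulated category of motives over $E-E[c]$, and show that its $\ell$-adic realization is the $\ell$-adic polylogarithm. The extension $\sK_\Lambda$ and the filtration of $S^n\sK_\Lambda(1)$ also exist motivically. So for $D$ as in the proof of Theorem \ref{A}, the class $\pol_n(D)$ is the realization of a class in $H^1_{\mathcal M}(L,\Fil^0)$.

Suppose that this class has been lifted to $H^1_{\mathcal M}(L,\Fil^a)$, with $a<n$. Its image in $H^1_{\mathcal M}(L,\gr^a)$ has zero realization by Proposition \ref{residue}, so it vanishes by $(\mathrm I_a)$. Hence the class lifts to $\Fil^{a+1}$. In the end we reach $\Fil^n$, and the normalized trace brings the class down to $F$. If $(\mathrm I_n)$ holds, the regulator tensored with $\Q_\ell$ is injective, and it is already surjective on the span of these classes. So that span is the whole group.
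\end{proof}

For $n=1$ the first hypothesis is empty. We recover the theorem of Kondo and Yasuda on the residues of $K_2(E)$, without the use of modularity.

\end{document}
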